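# Angled crested water waves with surface tension: self-similar solutions for every angle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two-dimensional capillary water wave equation when the fluid is initially a wedge at rest. For every opening angle in $(0,2\pi)$ we construct a self-similar solution of finite energy whose interface has a continuous tangent for all $t>0$. These solutions are found in conformal coordinates, where the fluid may overlap itself. We also prove that classical solutions, with a smooth embedded interface, exist at large amplitude: there are connected families, starting at the flat state, that attain every maximal slope and every chord-arc constant. Existence was previously known only for angles close to $\pi$.

## 1. Introduction

An ideal fluid of density one occupies a region $\Omega(t)\subset\mathbb C$ and is separated from vacuum by a curve $\Sigma(t)$. Its velocity is $\nabla\Phi$, the normal velocity of $\Sigma(t)$ is $\partial_n\Phi$, and
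$$\Delta\Phi=0\ \text{ in }\Omega(t),\qquad \Phi_t+\tfrac12|\nabla\Phi|^2=\sigma\,\partial_s\theta\ \text{ on }\Sigma(t).\tag{1.1}$$
Here $\sigma$ is the surface tension, $s$ is arc length with the fluid on the right, and $\theta$ is the tangent angle. Gravity can be included by passing to a freely falling frame.

For smooth data, local wellposedness is due to Wu [21] when $\sigma=0$ and to Beyer and Günther [6] when $\sigma>0$; see also [5]. For $\sigma=0$, Kinsey and Wu [17] and Wu [22] treated crests of angle less than $\pi/2$, and Agrawal [3] showed that such crests are rigid. Agrawal [1, 2] then extended this theory to $\sigma>0$, for crests mollified at a scale $\epsilon$ with $\sigma\lesssim\epsilon^{3/2}$. His energy is infinite at a true crest, and the regime $\sigma=1$, $\epsilon\to0$ is left open in [1].

The local model for that regime is a wedge at rest. Its only length scale is $(\sigma t^2)^{1/3}$, and in 1983 Keller and Miksis [16] computed the corresponding self-similar flows numerically. The first existence proof is the recent one of Carballeira, Castro-López, García-Juárez, Gómez-Serrano and Pasquariello [9], for wedges of sufficiently small slope. The analogous Hele-Shaw result of Agrawal and Patel [4] also requires an angle close to $\pi$.

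In this paper we make no smallness assumption, and prove the following.

1. Every wedge, of any angle in $(0,2\pi)$, has a self-similar evolution. This includes the acute angles of [1, 17, 22]. As in [1], the conformal formulation permits overlap. Some such allowance appears necessary, since the computed interfaces intersect themselves when the void has half-angle below about $2.87^\circ$ [7].
2. Smooth embedded solutions continue from the flat state until their chord-arc constant becomes unbounded. In particular there are smooth self-similar graphs with any prescribed maximal slope.

Section 2 derives the self-similar system, and §3 states the results. In §4 we truncate the problem. The a priori estimates are proved in §5, and limits are studied in §6. Section 7 controls embedded solutions at infinity, and §8 completes the proofs. Tools from function theory are collected in §9.

## 2. Notation and preliminaries

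Let $P_-=\{\zeta=\alpha+i\beta:\beta<0\}$, $D_r=\{|\zeta|<r\}$ and $D_r^-=D_r\cap P_-$. For a real interval $I$, let $D(I)$ be the disc with diameter $I$, and let $cI$ be the concentric dilate.

We write $\|\cdot\|$ for the norm of the Hardy space $\mathbb H^2$ of $P_-$. By Carleson's embedding theorem, $\int|w|^2|d\zeta|\le C\|w\|^2$ along any ray in $\overline{P_-}$. Also $\mathbb H^2\subset L^4(P_-)$. See [12] for Hardy spaces.

For $0<\nu<2$, the wedge $W_\nu$ of angle $\nu\pi$ is the image of $P_-$ under $Z_\nu(\zeta)=-i(i\zeta)^\nu$. Put
$$\theta_\nu=(\nu-1)\pi/2,\qquad e_\nu=e^{i\theta_\nu},\qquad c_\nu=\cos(\nu\pi/2),$$
so that $Z_\nu(\alpha)=e_\nu\alpha^\nu$ for $\alpha>0$.

### 2.1. The system

We consider holomorphic pairs $(Z,Q)$ on $P_-$ with $Z'\ne0$. They are always *symmetric*: $Z(-\bar\zeta)=-\overline{Z(\zeta)}$, $Q(-\bar\zeta)=\overline{Q(\zeta)}$, and $Z'>0$ on the negative imaginary axis. Write $Z_\alpha=|Z_\alpha|e^{i\theta}$ on $\mathbb R$, and
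$$Q=\phi+i\psi,\qquad \chi=\phi-\tfrac13|Z|^2,\qquad B=\tfrac29|Z|^2-\tfrac13\phi=\tfrac19|Z|^2-\tfrac13\chi .$$
With $\lambda=(\sigma t^2)^{1/3}$, define the conformal map of the fluid and the potential by
$$\Psi(\zeta,t)=\lambda Z(\lambda^{-1/\nu}\zeta),\qquad \Phi(\Psi(\zeta,t),t)=\lambda^2t^{-1}\phi(\lambda^{-1/\nu}\zeta).\tag{2.1}$$
Substitution turns (1.1) and the kinematic condition into
$$\chi_\beta=0,\qquad |Z_\alpha|\,\theta_\alpha=\tfrac12\chi_\alpha^2-B|Z_\alpha|^2\qquad\text{on }\mathbb R.\tag{2.2}$$
The first equation says that $\phi_\beta=\frac23\operatorname{Im}(Z\bar Z_\alpha)$. It also implies that the even extensions in $\beta$ satisfy
$$\Delta\chi=-\tfrac43|Z'|^2\quad\text{in }\mathbb C.\tag{2.3}$$

### 2.2. Fundamental identities

For a constant $\varepsilon\ge0$ set
$$\mathcal G=\frac{\chi_\alpha^2+\varepsilon}{2|Z_\alpha|}-B|Z_\alpha|,\qquad G=\frac{Q'^2+\varepsilon}{2Z'} .$$
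The function $G$ is holomorphic. The second equation in (2.2) is $\theta_\alpha=\mathcal G$ with $\varepsilon=0$.

**Lemma 2.1.** *If $\chi_\beta=0$ on $\mathbb R$, then*
$$\mathcal Ge^{-i\theta}=G+\tfrac13\phi\bar Z_\alpha-\tfrac23\bar Z\phi_\alpha,\tag{2.4}$$
$$\mathcal G\operatorname{Im}(Ze^{-i\theta})=\operatorname{Im}(ZG)+\tfrac12\phi\phi_\beta.\tag{2.5}$$

*Proof.* On $\mathbb R$ we have $\chi_\alpha=2\partial_\zeta\chi=Q'-\frac23\bar ZZ'$. Hence
$$\mathcal Ge^{-i\theta}=G-\tfrac23\bar ZQ'+\tfrac29\bar Z(\bar ZZ_\alpha-Z\bar Z_\alpha)+\tfrac13\phi\bar Z_\alpha .$$
The third term is $-\frac23i\bar Z\phi_\beta$, and $Q'=\phi_\alpha-i\phi_\beta$. This gives (2.4). Multiplying by $Z$ and taking imaginary parts gives (2.5). ∎

We will combine (2.5) with
$$\partial_\alpha\operatorname{Re}(Ze^{-i\theta})=|Z_\alpha|+\theta_\alpha\operatorname{Im}(Ze^{-i\theta}).\tag{2.6}$$

### 2.3. The excess length

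Taking square roots that are positive on the imaginary axis, define $a\in\mathbb R$, $w$ and $\mathcal E$ by
$$Z(0)=-ia,\qquad w=\sqrt{Z'}-\sqrt{Z_\nu'},\qquad \mathcal E=2\int_0^\infty\big(|Z_\alpha|-\operatorname{Re}(\bar e_\nu Z_\alpha)\big)\,d\alpha .$$
Note that $\operatorname{Re}(\bar e_\nu Z(0))=ac_\nu$.

**Lemma 2.2.** *If $w\in\mathbb H^2$, then $(1-|c_\nu|)\|w\|^2\le\mathcal E\le2\|w\|^2$. Along every ray from $0$,*
$$\int_{|\zeta|<r}|Z'-Z'_\nu|\,|d\zeta|\le C\big(\|w\|r^{\nu/2}+\|w\|^2\big).\tag{2.7}$$

*Proof.* For $\alpha>0$ the number $e^{-i\theta_\nu/2}\sqrt{Z'_\nu}$ is real. The integrand of $\mathcal E$ therefore equals
$$2\big(\operatorname{Im}(e^{-i\theta_\nu/2}w)\big)^2=|w|^2-\operatorname{Re}(\bar e_\nu w^2).$$
Since $\int_{\mathbb R}w^2=0$ and $w(-\alpha)=\overline{w(\alpha)}$, the integral $\int_0^\infty w^2$ is purely imaginary. As $|\operatorname{Im}e_\nu|=|c_\nu|$, the first claim follows. For the second, use $Z'-Z_\nu'=2w\sqrt{Z_\nu'}+w^2$. ∎

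## 3. Main results and discussion

### 3.1. Results

A **profile of angle $\nu\pi$** is a symmetric holomorphic pair $(Z,Q)$, smooth on $\overline{P_-}$, with the following properties.

- $Z'\neq0$ in $P_-$, and any real zeros of $Z'$ are isolated and of finite even order.
- $\theta$ can be chosen in $C^\infty(\mathbb R)$, and (2.2) holds at every point.
- $w\in\mathbb H^2$ and $K:=\frac12\iint_{P_-}|\nabla\phi|^2<\infty$.

The interface $Z(\mathbb R)$ is then a $C^1$ immersed curve. It is smooth away from the real zeros of $Z'$, which we call *branch points*.

A profile is **classical** if $Z$ is injective on $\overline{P_-}$. At a branch point the fluid covers an angle of at least $3\pi$, so a classical profile has none. Its interface is smooth and embedded, and its velocity is smooth up to the interface.

**Theorem 3.1.** *For every $\nu\in(0,2)$ there is a profile of angle $\nu\pi$. Every profile satisfies*
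$$K+\mathcal E=2a\cos(\nu\pi/2),\qquad \lim_{|\alpha|\to\infty}\operatorname{dist}(Z(\alpha),\partial W_\nu)=0.\tag{3.1}$$
*In particular $a>0$ if $\nu<1$, and $a<0$ if $\nu>1$. The only profile with $\nu=1$ is the flat one, $(\zeta,0)$.*

Let $N(Z)\in[1,\infty]$ be the chord-arc constant of $Z|_{\mathbb R}$, that is, the supremum of the ratio of arc length to chord length. We topologize classical profiles by convergence of $\nu$, uniform convergence of the odd function $\theta$ on $\mathbb R$, and locally uniform convergence of $(Z,Q)$ on $\overline{P_-}$.

**Theorem 3.2.** *For each sign there is a connected set $\mathcal C^\pm$ of classical profiles with $\pm(\nu-1)\ge0$, containing the flat profile, with the following properties.*

1. *Each member satisfies $\theta(\alpha)\to\theta_\nu$ as $\alpha\to+\infty$.*
2. *For every $N\in[1,\infty)$, some member has $N(Z)=N$.*
3. *For every $s\in(0,\infty)$, some member has as its interface a smooth graph $y=f(x)$ with $\sup|f'|=s$.*

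Thus either $\mathcal C^-$ contains a profile of every angle in $(0,\pi]$, or its chord-arc constants diverge while its angles stay away from $0$. The corresponding alternative holds for $\mathcal C^+$.

**Corollary 3.3.** *Let $\sigma>0$ and $0<\nu<2$. Formula (2.1) gives a solution of (1.1) for all $t>0$, on the immersed domain $\Psi(P_-,t)$ and away from any branch points. It starts from $W_\nu$ at rest, in the sense that*
$$\big\|\sqrt{\Psi_\zeta}-\sqrt{Z_\nu'}\big\|^2+\frac1\sigma\iint_{\Omega(t)}|\nabla\Phi|^2+\sup_{z\in\Sigma(t)}\operatorname{dist}(z,\partial W_\nu)\le C(\sigma t^2)^{1/3}.$$
*The interface has no corner for $t>0$, and its tip is at $-ia(\sigma t^2)^{1/3}$.*

As $\sigma\to0$ these solutions converge to the rigid wedge. As observed in [9] for small slopes, reversing time turns each non-flat classical profile into a smooth embedded wave that forms a corner in finite time.

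**Remark 3.4.** We do not prove that a *prescribed* angle far from $\pi$ has a classical profile. Nor do we exclude branch points, where the velocity may be unbounded, for overlapping profiles. Uniqueness, and crests other than exact wedges, are not addressed.

### 3.2. Discussion

We use degree theory on truncated problems, an approach developed for the Navier–Stokes equations in [15, 18]. The proof in [9] also uses degree theory, together with the vanishing of the relative energy and a stress balance, for graphs of small slope. Four steps let us work without smallness.

1. *Truncation.* We replace the distant parts of the interface by rigid walls along the faces of the wedge. The resulting boundary terms in the energy identity have the good sign, and a calibration bounds the energy for every angle.
2. *Regularity.* The energy is supercritical. However, $\chi$ is superharmonic, so (2.2) bounds the curvature from one side. This makes (2.2) a nonlocal Liouville equation, to which we apply the method of Brezis and Merle [8]; compare [10].
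3. *Absence of corners.* Identity (2.4) is a self-similar version of the conformal equations of [11]. It shows that $e^{-i\theta}$ is the boundary value of a holomorphic function plus a continuous function. By Lindelöf's theorem it cannot jump.
4. *The far field.* At distance $X$ the interface carries waves of length $X^{-2}$, whose slope the energy does not control. We propagate the smallness of $1-\cos\theta$ down to that scale. The same positive quantity appears in the nonexistence proof for solitary waves of Ifrim and Tataru [13].

## 4. The truncated equations

Fix a compact interval $J\subset(0,2)$ with $1$ in its interior, and let $\Lambda$ be large. Until §7, constants depend only on $J$ unless otherwise indicated.

Take $\nu\in J$ and an odd function $\theta\in C^{1/4}[-\Lambda,\Lambda]$ with
$$\gamma:=\theta_\nu-\theta(\Lambda),\qquad|\gamma|\le\pi/8 .$$
We call $(-\Lambda,\Lambda)$ the *free part*. Extend $\theta$ by $\pm\theta_\nu$ on the *walls* $\pm\alpha>\Lambda$, so that it jumps by $\gamma$ at $\pm\Lambda$. Define
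$$Z'=Z_\nu'\exp\Big(\frac1\pi\int_{-\Lambda}^{\Lambda}\frac{\theta(s)-\theta_\nu\operatorname{sgn}s}{\zeta-s}\,ds\Big).$$
Then $\arg Z'=\theta$ on $\mathbb R$. For $|\zeta|>\Lambda$ the exponential is a real power series in $\zeta^{-2}$. As $\nu<2$, there is a primitive of the form
$$Z=Z_\nu(1+d\zeta^{-2}+\cdots),\qquad|\zeta|>\Lambda,$$
with real coefficients. Hence $Z(\Lambda)=Re_\nu$ for some $R\in\mathbb R$, and $g:=\frac23\operatorname{Im}(Z\bar Z_\alpha)$ vanishes on the walls. Set
$$\phi(\zeta)=\frac1\pi\int g(s)\log\frac{\Lambda}{|\zeta-s|}\,ds,\qquad m=\int g,\qquad \varepsilon=\frac{|1-\nu|}{\Lambda^2(1+|d|)},$$
and let $Q$ be the symmetric holomorphic function with real part $\phi$. Then $\chi_\beta=0$ on $\mathbb R$, $w\in\mathbb H^2$, and $Q'=-m/(\pi\zeta)+O(|\zeta|^{-2})$.

Locally, $Z'$ is $(\zeta^2-\Lambda^2)^{\gamma/\pi}$ times a nonvanishing Hölder function. So $Z'$, $1/Z'$ and $Q'$ lie locally in the Hardy class of exponent $6$, which justifies the uses of the theorems of Cauchy, Green and Stokes below. Their boundary values depend continuously on $(\nu,\theta)$ in $L^6_{loc}$, and are bounded there on bounded sets. The same then holds for $\mathcal G$ in $L^2(-\Lambda,\Lambda)$. Thus
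$$\mathcal F(\nu,\theta)(\alpha)=\int_0^\alpha\mathcal G$$
is a continuous compact map into the odd functions in $C^{1/4}$. A **truncated solution** is a fixed point $\theta=\mathcal F(\nu,\theta)$.

Let $\phi_1=\phi+\frac m\pi\log^+(|\zeta|/\Lambda)$. For bounded $f$ with $\nabla f\in L^2(P_-)$, Green's formula gives
$$\int fg=\iint_{P_-}\nabla f\cdot\nabla\phi_1+m\bar f,$$
where $\bar f$ is the mean of $f$ on the half circle $|\zeta|=\Lambda$. That mean vanishes for $\phi_1$. Therefore
$$K_*:=\frac12\int\phi g+\frac{m^2}{2\pi\nu}=\frac12\iint_{P_-}|\nabla\phi_1|^2+\frac{m^2}{2\pi\nu},$$
and
$$\Big|\int fg\Big|\le C\sqrt{K_*}\,\big(\|\nabla f\|_{L^2}+\|f\|_\infty\big).\tag{4.1}$$
If $L=\int_{-\Lambda}^\Lambda|Z_\alpha|$, then $\mathcal E=L-2R+2ac_\nu$.

**Lemma 4.1.** *If $\theta=\mu\mathcal F(\nu,\theta)$ with $0\le\mu\le1$, then*
$$\mu\big(K_*+\pi\varepsilon d/\nu^2\big)+L-2R\cos\gamma=0.\tag{4.2}$$

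*Proof.* Integrate (2.6) over the free part and use (2.5). The left side gives $2R\cos\gamma$. On the walls $Q'$ and $Z/Z'$ are real, so $\operatorname{Im}(ZG)=0$ there. By Cauchy's theorem, $\int\operatorname{Im}(ZG)$ is $\pi$ times the coefficient of $1/\zeta$ in $ZG$ at infinity. Since $Z/Z'=\zeta/\nu+2d/(\nu^2\zeta)+\cdots$, the integral equals $m^2/(2\pi\nu)+\pi\varepsilon d/\nu^2$. ∎

We record two more forms of the equation for a truncated solution. First, fix $\alpha_0\in[-\Lambda,\Lambda]$. By (2.4) there is a primitive $H$ of $-iG$, continuous on $\overline{P_-}$, such that
$$e^{-i\theta}=H+\tfrac23i\bar Z\phi-i\int_{\alpha_0}^\alpha\phi\,d\bar Z\quad\text{on the free part.}\tag{4.3}$$
On the right wall $Q'$ and $e_\nu G$ are real, so $\psi$ and $\operatorname{Re}(e_\nu H)$ are constant there.

Second, the even extension of $\omega=\log|Z'|$ satisfies
$$\Delta\omega=2\,d\theta=2(\mathfrak p-\mathfrak n),\tag{4.4}$$
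where $\mathfrak p,\mathfrak n\geq0$ are measures on $[-\Lambda,\Lambda]$. Their densities are $\frac{\chi_\alpha^2+\varepsilon}{2|Z_\alpha|}+B^-|Z_\alpha|$ and $B^+|Z_\alpha|$, and at $\pm\Lambda$ they have atoms $\gamma^+$ and $\gamma^-$ respectively.

## 5. Main a priori estimate

**Proposition 5.1.** *There is $\Lambda_0$ such that every truncated solution with $\Lambda\ge\Lambda_0$ satisfies*
$$K_*+\mathcal E+|a|+\|w\|\le C,\qquad |\gamma|\le C\Lambda^{-\nu/2}\le\frac\pi{16},\qquad |Z-Z_\nu|\le C(1+|\zeta|^{\nu/2}).\tag{5.1}$$
*For $r\le4\Lambda$, the functions $Z,\phi,\chi$ are bounded in $W^{1,2}(D_r^-)$ by a constant $C(r)$.*

*Proof.* For large $\Lambda$ we have $|\pi\varepsilon d/\nu^2|\le\frac14|1-\nu|$. So (4.2) gives $R\ge-1$, and then
$$K_*+L-2R\le1,\qquad K_*+\mathcal E+2R(1-\cos\gamma)\le2ac_\nu+\tfrac14|1-\nu|.\tag{5.2}$$
Put $\rho=(1+K_*)^{1/4}$.

**Step 1: area growth.** Let $A(r)=\iint_{\{|Z|<r\}}|Z'|^2$, the integral being taken in $P_-$. Let $M=\sup_{r\ge\rho}A(r)/r^2$, which is finite. For $r\geq\rho$ and $j=4,6$, dyadic summation gives
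$$\iint_{\{|Z|>r\}}|Z|^{-j}|Z'|^2\le CMr^{2-j}.$$
Take $h$ with $\nabla h(z)=z/\max(r,|z|)^2$, so that $\Delta h=2r^{-2}1_{|z|<r}$. Green's formula for $h\circ Z$ and (4.1) give
$$\frac{2A(r)}{r^2}=\nu\pi+\frac32\int\frac{g}{\max(r,|Z|)^2}\le2\pi+C\sqrt{K_*}\,\rho^{-2}(\sqrt M+1).$$
Hence $M\le C$.

**Step 2: calibration.** Write $Z=|Z|e^{i\vartheta}$. Choose a $2\pi$-periodic function $k$, bounded in $C^2$ uniformly for $\nu\in J$, with $|k|\le1$, $k(\theta_\nu)=1$ and $k(\pi-\theta_\nu)=-1$. We also require $k=0$ in fixed neighborhoods of $\pm\pi/2$.

Let $b=(|Z|-\rho)_+$ and $f=b\,k'(\vartheta)|Z|^{-2}$. On $\mathbb R$ we have $d\vartheta=-\frac32g|Z|^{-2}d\alpha$. Integrating by parts, with $ds=|Z_\alpha|d\alpha$, we get
$$0\le\int_{\mathbb R}\big(ds-k(\vartheta)\,db\big)=L-2R+2\rho-\frac32\int fg .$$
By Step 1, $\|\nabla f\|_{L^2}+\|f\|_\infty\le C/\rho$. By (4.1) and (5.2), the right side is at most $1-K_*+C(1+K_*)^{1/4}$. Thus $K_*\le C$, and the integral on the left is bounded.

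The curve starts at $-ia$ and needs length at least $c|a|$ to leave the cones in which $k=0$. Hence $|a|\le C$. Now (5.2) bounds $\mathcal E$ and $R(1-\cos\gamma)$, and Lemma 2.2 bounds $w$ and $Z-Z_\nu$. In particular $R\ge\frac12\Lambda^\nu$ for large $\Lambda$. This proves (5.1).

**Step 3: the constant in $\phi$.** We now have bounds for $Z'$, $\nabla\phi$ and $\nabla\chi$ in $L^2(D_r^-)$. It remains to bound the mean $c_0$ of $\phi$ on $D_1^-$.

Let $\xi=\xi_0(|Z|/\rho_1)$, where $\xi_0\ge0$ is a smooth cutoff equal to $1$ near $0$. By (2.7),
$$\int\xi\,d\bar Z=2\rho_1\cos\theta_\nu\int_0^\infty\xi_0+O(\rho_1^{1/2}).$$
Fix $\rho_1$ so that this has modulus at least $1$. Then $\xi$ is supported in a fixed disc $D_{r_1}$, and we take $\Lambda_0>r_1$.

Multiply (2.4) by $\xi$ and integrate over $\mathbb R$. The left side is $-i\int\xi_\alpha e^{-i\theta}=O(1)$. Since $|\nabla\xi|\le C|Z'|$, Stokes' theorem bounds $\int\xi G\,d\alpha$, $\int\xi\bar Z\,d\phi$ and $\int\xi(\phi-c_0)\,d\bar Z$ by
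$$C\iint_{D_{r_1}^-}\big(1+|\nabla\phi|^2+|Z'|^2+|\phi-c_0||Z'|^2\big).$$
The last term is bounded, as we see by testing (2.3) with $|\phi-c_0|$ times a cutoff. Hence $|c_0|\le C$. ∎

**Proposition 5.2.** *For $r\le2\Lambda$, every such solution satisfies*
$$\|Z_\alpha\|_{L^4(-r,r)}+\|Z'\|_{L^8(D_r^-)}+\|\chi\|_{C^{1,1/2}(D_r)}\le C(r).$$

*Proof.* By (2.3), $\chi$ is superharmonic, so it is bounded below by its means on unit discs. Hence $B\le M=M(r)$ on $D_{r+3}$. Testing (2.3) with a logarithmic cutoff gives, for short intervals $I\subset[-r-3,r+3]$,
$$A(I):=\iint_{D(I)}|Z'|^2\le C(r)\,\big|\log|I|\big|^{-1/2}.\tag{5.3}$$

Write $L(I)=\int_I|Z_\alpha|$, and suppose $ML(4I)\le\pi/16$. Then $\mathfrak n(4I)\le\pi/8$. Let $U\geq0$ be the potential of $\mathfrak n|_{4I}$ from Lemma 9.1. By (4.4), $\omega-U$ is subharmonic in $D(4I)$, so $e^{2(\omega-U)}\le C|I|^{-2}A(4I)$ on $D(I)$. Lemma 9.1 with $p=4$ gives
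$$\int_I|Z_\alpha|^4\le\frac{CA(4I)^2}{|I|^3},\qquad\iint_{D(I)}|Z'|^8\le\frac{CA(4I)^4}{|I|^6},\qquad L(I)\le C_0A(4I)^{1/2}.\tag{5.4}$$

Take $I_0$ centered in $[-r-2,r+2]$, of a fixed length so small that $16C_0MA(I_0)^{1/2}\le\pi/16$. This is possible by (5.3). We claim that $ML(I)\le\pi/16$ whenever $10I\subset I_0$.

The claim holds for very short $I$, by absolute continuity. Suppose it holds for lengths up to $l$, and let $|I|\le2l$. Divide $I$ into 16 equal parts $I'$. The claim applies to each $4I'$, so summing the last inequality in (5.4) proves it for $I$.

Thus (5.4) holds on intervals of a fixed length, which gives the bounds on $Z'$. Then (2.3) bounds $\chi$ in $W^{2,4}(D_r)\subset C^{1,1/2}$. ∎

## 6. Compactness

Consider a sequence of truncated solutions with either $\Lambda_n=\Lambda$ fixed, or $\Lambda_n\to\Lambda=\infty$. Since $|w_n(-iy)|\le Cy^{-1/2}$, we have $|Z_n'(-iy_0)|\ge c$ for a fixed large $y_0$. We apply §5, Lemma 9.2 and Helly's theorem. Along a subsequence the following hold locally in $|\zeta|<2\Lambda$.

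- $\nu_n,\gamma_n,\varepsilon_n$ converge to limits $\nu,\gamma,\varepsilon$.
- $Z_n,Q_n$ converge uniformly up to the boundary, and $\chi_n$ converges in $C^1$. By Hurwitz's theorem, $Z'\ne0$ in $P_-$.
- $\mathfrak p_n\rightharpoonup\mathfrak p$, $\mathfrak n_n\rightharpoonup\mathfrak n$, and $\theta_n\to\theta$ pointwise, with $d\theta=\mathfrak p-\mathfrak n$.
- $Z_{n,\alpha}\to Z_\alpha=e^{\omega+i\theta}$ almost everywhere and in $L^1$.

Let $j(\alpha)$ be the jump of $\theta$ at $\alpha$, and let $S=\{\alpha:\mathfrak p(\{\alpha\})\ge\pi\}$, a locally finite set. Near any point outside $S$, Lemma 9.2(b) bounds $\mathcal G_n$ in $L^p$ for some $p>1$. Thus $d\theta=\mathcal G\,d\alpha$ on $(-\Lambda,\Lambda)\setminus S$. By Fatou's lemma,
$$(\chi_\alpha^2+\varepsilon)/|Z_\alpha|\ \text{ is integrable on bounded subsets of }(-\Lambda,\Lambda).\tag{6.1}$$

**Lemma 6.1.** *If $|\alpha_0|<\Lambda$, then $j(\alpha_0)\in2\pi\mathbb Z$. If $\Lambda<\infty$, then $\cos j(\Lambda)=\cos\gamma$.*

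*Proof.* In the first case let $e_n=e$ be any unit complex number. In the second let $\alpha_0=\Lambda$ and $e_n=e_{\nu_n}\to e$. Write (4.3) as $e^{-i\theta_n}=H_n+h_n$, where $h_n$ converges locally uniformly to a continuous function $h$.

Since $Q'=2\partial_\zeta\chi+\frac23\bar ZZ'$, we have $|G_n|\le C(|Z_n'|+|Z_n'|^{-1})$. By Lemma 9.2(b), $G_n$ is bounded in $L^1$ on a small half annulus about $\alpha_0$ whose closure misses $S$. So $H_n$ has uniformly bounded variation on some half circle in this annulus.

The left endpoint of that half circle lies in the free part, so $H_n$ is uniformly bounded on it. Also $\operatorname{Re}(e_nH_n)$ is uniformly bounded on the diameter, because in the second case it is constant on the wall. By the maximum principle, $\exp(\pm e_nH_n)$ are uniformly bounded in a fixed half disc.

Let $E$ be a subsequential limit of $\exp(e_nH_n)$. To the left of $\alpha_0$ its boundary values are $\exp(e(e^{-i\theta}-h))$, and these have a limit at $\alpha_0$. By Lindelöf's theorem, $E(\alpha_0-iy)$ has the same limit as $y\to0$. On the other hand, the bounded harmonic function $\log|E|$ tends along this vertical line to the mean of its two one-sided boundary limits. Those limits are therefore equal.

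In the first case this says that $\operatorname{Re}(e\,e^{-i\theta})$ does not jump, for any $e$. In the second case the two limits are $\cos j(\Lambda)-\operatorname{Re}(eh(\Lambda))$ and $\cos\gamma-\operatorname{Re}(eh(\Lambda))$. ∎

**Proposition 6.2.** *Let $\Lambda\ge\Lambda_0$, and let $\nu_*$ be an endpoint of $J$. There is a compact connected set of truncated solutions that contains the flat one and projects onto the interval between $1$ and $\nu_*$.*

*Proof.* We first show that $S=\emptyset$ for any sequence as above with $\Lambda$ fixed.

If $\nu=1$, then (5.2) gives $\mathcal E_n\to0$. So $Z'=1$ and $\mathfrak p=\mathfrak n$, whose atoms are at most $\pi/16$.

Suppose $\nu\ne1$. Cauchy's estimate and (5.1) give $|d_n|\le C\Lambda^2$, so $\varepsilon>0$. By Lemma 9.2(a) and (6.1), $j<\pi$ everywhere on $[-\Lambda,\Lambda]$. In the free part $\mathfrak n$ has no atoms, so $S\subset\{\pm\Lambda\}$. If $\Lambda\in S$, then $15\pi/16\le j(\Lambda)<\pi$, contrary to Lemma 6.1. By symmetry $S=\emptyset$.

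It follows that $\theta_n$ is bounded in $W^{1,p}(-\Lambda,\Lambda)$ for some $p>1$, and hence in a Hölder space. Then $|Z_{n,\alpha}|\asymp|\alpha^2-\Lambda^2|^{\gamma_n/\pi}$ on the free part, so $\theta_n$ is bounded in $W^{1,2}$. The set of truncated solutions is thus compact, and by (5.1) it avoids $|\gamma|=\pi/8$.

Now let $\nu=1$ and $\theta=\mu\mathcal F(1,\theta)$. By (4.2), $L\le2R\cos\gamma$. The free arc joins $-R$ to $R$, so it is straight and $\theta=0$. Since $\mathcal F(1,0)=0$, the Leray–Schauder degree at $\nu=1$ equals $1$.

After subtracting $\theta_\nu\alpha/\Lambda$ from $\theta$, the constraint on $\gamma$ does not depend on $\nu$. The continuation theorem of Leray and Schauder [19] completes the proof. ∎

**Proposition 6.3.** *If $\Lambda_n\to\infty$, the limit $(Z,Q)$ is a profile, and $S$ is its set of branch points.*

*Proof.* Here $\varepsilon=0$ and $\mathfrak n$ has no atoms. Lower semicontinuity gives $w\in\mathbb H^2$ and $K<\infty$. By Lemma 6.1, removing the jumps of $\theta$ does not change $e^{i\theta}$, and leaves a primitive of $\mathcal G$. Only smoothness remains to be shown.

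Fix $\alpha_0$, write $j(\alpha_0)=2\pi k$ with an integer $k\ge0$, and set
$$f=\frac{Z'}{(\zeta-\alpha_0)^{2k}},\qquad V=\frac{Q'}{(\zeta-\alpha_0)^k},\qquad v=\frac{\chi_\alpha}{(\alpha-\alpha_0)^k}.$$
We work near $\alpha_0$. By Lemma 9.2(a), $f$ is bounded, and hence so is $Q'$. The measure $\Delta\log|f|=2\mathcal G\,d\alpha$ has no atoms, so Lemma 9.1 gives $1/f\in L^p(d\alpha)$ for every finite $p$. On $\mathbb R$,
$$V=v+\tfrac23(\alpha-\alpha_0)^k\bar Zf,\qquad\partial_\alpha\arg f=\mathcal G=\frac{v^2}{2|f|}-B|Z_\alpha|.\tag{6.2}$$

By (6.1), $v\in L^2$. The function $V$ is a bounded function divided by an outer function, so Smirnov's theorem places it locally in the Hardy class of exponent $2$. As $v$ is real, $\operatorname{Im}V$ is bounded on $\mathbb R$. The theorem of M. Riesz gives $V,v\in L^p$ for all finite $p$. Thus $\mathcal G\in L^2$, and $\log f\in C^{1/2}$ by Privalov's theorem.

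If $\log f\in C^{l,1/2}$, then (6.2) and Privalov's theorem give in turn $V\in C^{l,1/2}$, $\mathcal G\in C^{l,1/2}$ and $\log f\in C^{l+1,1/2}$. So $\log f$ and $V$ are smooth up to the boundary. ∎

## 7. The far field of chord-arc solutions

If $N(Z)<\infty$, the argument principle and the relation $Z\sim Z_\nu$ at infinity show that $Z$ is injective on $\overline{P_-}$. In this section constants may also depend on $N$.

**Proposition 7.1.** *For $N<\infty$ and $\delta>0$ there is $\alpha_*$, independent of $\Lambda$, such that every truncated solution with $N(Z)\le N$ satisfies $|\theta-\theta_\nu|\le\delta$ on $[\alpha_*,\infty)$.*

*Proof.* Take a sequence of such solutions and points $\alpha_0<\Lambda$ with $\alpha_0\to\infty$. Then $\gamma\to0$. Since $\theta$ is continuous on the free part and ends at $\theta_\nu-\gamma$, it suffices to show that $e^{i(\theta(\alpha_0)-\theta_\nu)}\to1$ along a subsequence of every such sequence.

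We rotate, writing $Z=x+i\eta$ for $\bar e_\nu Z$ and $\theta$ for $\theta-\theta_\nu$. Put
$$X=x(\alpha_0)\sim\alpha_0^\nu,\qquad\ell=X^{1/10},\qquad\varsigma=X^{-1}\log X .$$

**Step 1: rough bounds.** The bound on $K_*$ gives $|Q'|\le C/|\beta|$. Lemma 9.3 and (5.1) give $\|g\|_{L^q(\alpha-2,\alpha+2)}\le C(1+|\alpha|)^3$. Subtracting the Cauchy integral of this part of $g$ and reflecting, we obtain
$$|Q'|\le C(1+|\alpha|)^3|\beta|^{-1/q}\qquad\text{for }|\beta|\le1.$$
Together these bounds give $\int|Q'||d\zeta|\le C\log(2+r)$ on vertical segments in $D_r^-$, and on half circles in $D_r^-$ centered on $\mathbb R$. Thus $|Q|\le C\log(2+|\zeta|)$.

The kinematic condition reads
$$d\psi=\tfrac23(x\,d\eta-\eta\,dx).\tag{7.1}$$
As $\eta=0$ on the wall, for large $\alpha$ this gives $\eta/x=\frac32\psi x^{-2}-3\int_\alpha^\infty\psi x^{-3}dx$. Hence $|\eta|\le Cx^{-1}\log x$.

From now on $\zeta$ denotes the variable $|Z_\nu'(\alpha_0)|(\zeta-\alpha_0)$. The equations keep their form, with a new $\varepsilon\le CX^{-2}$, and the right wall becomes $(b,\infty)$ with $b>0$. The norm $\|w\|$ is unchanged, and $1-\cos\theta\le2|w|^2/|Z_\nu'|$. So in $D_{4\ell}^-$ and on its diameter, respectively,
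$$Z=X+\zeta+O(\sqrt\ell),\quad|Q|\le C\log X;\qquad|\eta|\le C\varsigma,\quad\int_{-4\ell}^{4\ell}(1-\cos\theta)\le C.\tag{7.2}$$
By the maximum principle, $|\operatorname{Im}Z|\le C(\varsigma+|\beta|)$ in $D_{3\ell}^-$. The interior gradient estimate and Lemma 9.3 yield
$$\int_{-y}^y|Z_\alpha|\le C(y+\varsigma),\qquad y\le\ell.\tag{7.3}$$

By (7.1) and (7.3), $\operatorname{Im}(Z-\zeta-\frac3{2X}Q)$ differs from its value at $0$ by $O(\varsigma(|\alpha|+\varsigma)/X)$ on $(-\ell,\ell)$. It is $O(\sqrt\ell)$ in $D_\ell^-$. For $X^{-2}\le y\le\sqrt\ell$, its gradient at $-iy$ is therefore $O(\varsigma^2/(Xy)+\varsigma^2+\ell^{-1/2})$. Uniformly in this range,
$$Z'(-iy)=1+\tfrac3{2X}Q'(-iy)+o(1).\tag{7.4}$$

**Step 2: the stress balance.** On the free part, (4.3) becomes
$$\cos\theta=\operatorname{Re}H+\tfrac23\eta\phi-\int_0^\alpha\phi\,d\eta,\qquad-\sin\theta=\operatorname{Im}H+\tfrac23x\phi-\int_0^\alpha\phi\,dx.\tag{7.5}$$
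Write $d\eta=\frac\eta x\,dx+\frac3{2x}\,d\psi$. Stokes' theorem on the half disc over $[0,\alpha]$, with Step 1, gives $\int_0^\alpha\phi x^{-1}d\psi=O(X^{-1}\log^2X)$. So $\int_0^\alpha\phi\,d\eta=o(1)$. Since $\operatorname{Re}H$ is constant on the wall and $\gamma\to0$,
$$\operatorname{Re}H=\cos\theta+o(1)\quad\text{uniformly on }(-4\ell,4\ell).$$
Also $|H|\le CX\log X$ on the free part of this interval.

We have $\iint_{D_{4\ell}^-}|G||Z'|\le C$. By the coarea formula there is $\rho\in(2\ell,3\ell)$ such that $\int|dH|\le C/\ell$ over the set $\{|Z-X|=\rho\}\cap D^-_{4\ell}$. Each arc of this set has an endpoint on the free part, because the circle meets the free boundary and meets the wall at most once.

Let $\mathcal D$ be the component of $\{|Z-X|<\rho\}$ containing $D_\ell^-$. The maximum principle gives $|\operatorname{Re}H|\le2$ in $\mathcal D$. In particular $y|H'(-iy)|\le C$ for $y\le\sqrt\ell$. Define
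$$P(y)=\frac1\pi\int_{-\ell}^\ell\frac{y\,(1-\cos\theta)}{\alpha^2+y^2}\,d\alpha .$$
Then $P(y)=1-\operatorname{Re}H(-iy)+o(1)$ for $y\le\sqrt\ell$, and $P(\sqrt\ell)=o(1)$ by (7.2). Hence
$$P(y)\le\int_y^{\sqrt\ell}|H'(-is)|\,ds+o(1).\tag{7.6}$$

**Step 3: descent to the wavelength.** Let $F=\frac23XQ-iH$. By (7.3) and (7.5), on the free part of $(-\ell,\ell)$,
$$\operatorname{Re}F=-\sin\theta+O((|\alpha|+\varsigma)\log X).$$
On the wall $\operatorname{Im}F$ is constant, so the even extension of $\operatorname{Re}F$ is harmonic across the wall. By Step 2 and the maximum principle, $|\operatorname{Re}F|\le CX\log X$ in $\mathcal D$.

With the harmonic measure of Lemma 9.4, put
$$\mu(y)=\sup_{|\zeta+iy|\le y/2}\int_{\mathbb R}|\sin\theta|\,d\,\mathrm{hm}_\zeta\le1 .$$
That lemma and the gradient estimate give, for $y\le\sqrt\ell$,
$$y|F'(-iy)|\le C\mu(y)+CX\log X\sqrt{y/\ell}+o(1).\tag{7.7}$$
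Since $XQ'=\frac32(F'+iH')$, we get $|Q'(-iy)|\le C/(Xy)+C\log X/\sqrt{y\ell}$. By (7.4) there is a fixed $M_0$ such that, for $M_0X^{-2}\le y\le\sqrt\ell$,
$$|Z'(-iy)-1|\le\tfrac12,\qquad|H'(-iy)|\le|Q'|^2+\varepsilon\le\frac C{X^2y^2}+\frac{C\log^2X}{y\ell}+\frac C{X^2}.\tag{7.8}$$
Now (7.6) gives $\limsup P(MX^{-2})\le C/M$ for each $M\ge M_0$. Therefore
$$\mathcal J(M):=\limsup X^2\int_{|\alpha|<MX^{-2}}(1-\cos\theta)\,d\alpha\le C,$$
with $C$ independent of $M$.

**Step 4: improvement.** Fix $M'>M\ge M_0$ and $\kappa>0$. The set where $|\alpha|<M'X^{-2}$ and $|\sin\theta|>\kappa$ eventually has measure at most $C\kappa^{-2}X^{-2}$. By Lemma 9.4,
$$\limsup\mu(MX^{-2})\le\kappa+C\kappa^{-1}M^{-1/2}+C\sqrt{M/M'}.$$
Take $\kappa=M^{-1/4}$ and let $M'\to\infty$. Then (7.7) and (7.8) give $\limsup X^{-1}|Q'(-iMX^{-2})|\le CM^{-5/4}$, and so
$$\limsup X^{-2}|H'(-iMX^{-2})|\le CM^{-5/2}.$$

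In (7.6), use this bound and Fatou's lemma for $M\le X^2s\le M'$, and use (7.8) for larger $s$. Letting $M'\to\infty$ gives $\limsup P(MX^{-2})\le CM^{-3/2}$. Thus $\mathcal J(M)\le CM^{-1/2}$. As $\mathcal J$ is nondecreasing, it vanishes identically.

**Step 5: conclusion.** Rescale once more, setting $f(\zeta)=Z'(X^{-2}\zeta)$. In this variable $e^{i\theta}\to1$ in $L^1_{loc}$, by Step 4. The density of $\mathfrak n$ is at most $C|f|$, and its atom tends to zero. By (7.8) and Lemma 9.3, Lemma 9.2 applies on $D_{2M_0}$.

Let $j\ge0$ be the mass at $0$ of the limit of $\mathfrak p$. Since $e^{i\theta}\to1$, we have $j\in2\pi\mathbb Z$. Koebe's distortion theorem gives $|f(-iy)|\ge cy$ for $y\le M_0$, so $j\le\pi$ by Lemma 9.2(a). Hence $j=0$.

The oscillation of $\theta$ on a small fixed interval about $0$ is therefore eventually small. It follows that $e^{i\theta(0)}\to1$. ∎

## 8. Proof of the main results

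*Proof of Theorem 3.1.* Existence follows from Propositions 6.2 and 6.3, with any $J$ containing $\nu$. Now let $(Z,Q)$ be any profile, and write $\bar e_\nu Z=x+i\eta$. By (2.2), $Q'$ vanishes at a branch point to at least half the order of $Z'$. So $G$ is continuous on $\overline{P_-}$.

*The energy identity.* The nontangential maximal theorem shows that
$$\sup_{|\zeta|=r}|w|^2+\int_{|\zeta|=r}|Q'|^2|d\zeta|$$
is integrable in $r$. It is therefore $o(1/(r\log r))$ along a sequence $r\to\infty$. On these half circles $Z'/Z_\nu'=1+o(r^{-\nu/2})$, and $\phi=O(\sqrt{\log r})$ because $K<\infty$. The integrals of $|ZG|$ and $|\phi\nabla\phi|$ over them thus tend to $0$. Since $\eta(r)=O(r^{\nu/2})$, we also have $\operatorname{Re}(Ze^{-i\theta})(r)=x(r)+o(1)$.

Integrate (2.6) over $(-r,r)$, using (2.5) and the theorems of Cauchy and Green. This gives
$$2x(r)=\int_{-r}^r|Z_\alpha|+K+o(1),$$
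which is the identity in (3.1).

If $\nu\neq1$, then $\mathcal E>0$, since $Z_\nu$ is not smooth at $0$. This determines the sign of $a$. If $\nu=1$, then $w=0$ and $Q'=0$, and (2.2) forces $(Z,Q)=(\zeta,0)$.

*The asymptote.* For large $\alpha>0$ let $\vartheta=\arctan(\eta/x)$, which tends to $0$. Let $\xi=\min(1,(|Z|-X)_+)$ with $X$ large. Since $w\in L^4(P_-)$, we have $\iint_{\{|Z|<r\}}|Z'|^2\le Cr^2$ for $r\geq1$. The kinematic condition and Green's formula give
$$\int_0^\infty\vartheta\,d\xi=\frac34\iint_{P_-}\nabla(\xi|Z|^{-2})\cdot\nabla\phi=o(1/X).$$
Because $\mathcal E<\infty$, we have $\partial_s\eta\in L^2(ds)$ and $|Z|=s+\text{const}+o(1)$ on this half of the curve. So $d\xi$, which has integral $1$, is carried by an arc of length at most $2$. On that arc $\vartheta$ oscillates by $o(1/X)$. Hence $\vartheta=o(1/X)$ there, and $\eta\to0$. ∎

*Proof of Theorem 3.2.* Fix a sign and $N>1$. Choose $J$ so that $1/\sin(\nu\pi/2)>N$ at both endpoints. Comparing distant points on the two walls shows that truncated solutions satisfy $N(Z)\ge1/\sin(\nu\pi/2)$.

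The number $1/N(Z)$ is the infimum of the moduli of the averages of $e^{i\theta}$ over intervals of arc length. It is therefore continuous under uniform convergence of the tangent as a function of arc length. Measuring arc length in units of $L$, we see that it is continuous on truncated solutions with $\Lambda$ fixed.

In the continuum of Proposition 6.2, let $\mathcal K_\Lambda$ be the component of $\{N(Z)\le N\}$ containing the flat solution. A component of a proper closed subset of a continuum meets the boundary of that subset. So $\mathcal K_\Lambda$ contains a solution with $N(Z)=N$.

Take any sequence of members of $\mathcal K_{\Lambda_n}$, with integers $\Lambda_n\to\infty$. A subsequence converges to a profile, by Proposition 6.3. The limit satisfies $N(Z)\le N$, so it is classical and $S=\emptyset$. Hence $\theta_n\to\theta$ locally uniformly. By Proposition 7.1 the convergence is uniform on $\mathbb R$, and $\theta(+\infty)=\theta_\nu$. The arc length functions converge locally uniformly, so $N(Z_n)\to N(Z)$.

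Let $\mathcal C_N$ be the set of all these limits. The continua $\mathcal K_n$ have a common point and a precompact union, so their limit set $\mathcal C_N$ is connected. It contains the flat profile and a profile with $N(Z)=N$. Thus $\mathcal C^\pm=\bigcup_{N>1}\mathcal C_N$ is connected and satisfies (1) and (2).

Finally, $\|\theta\|_\infty$ is continuous on $\mathcal C^\pm$, and $N(Z)\le1/\cos\|\theta\|_\infty$ whenever $\|\theta\|_\infty<\pi/2$. By (2), $\|\theta\|_\infty$ takes every value in $[0,\pi/2)$. This proves (3). ∎

*Proof of Corollary 3.3.* Apply (2.1) to a profile from Theorem 3.1. The three terms in the estimate equal $\lambda\|w\|^2$, $2\lambda K$ and $\lambda\sup_\alpha\operatorname{dist}(Z(\alpha),\partial W_\nu)$. ∎

## 9. Appendix

**Lemma 9.1** (after [8]). *For a measure $\mu\ge0$ on an interval $I$, let*
$$U\mu(\zeta)=\frac1\pi\int_I\log\frac{|I|}{|\zeta-s|}\,d\mu(s).$$
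*Then $\Delta U\mu=-2\mu$, and $U\mu\ge0$ on $D(I)$. If $p\,\mu(I)\le\tau\pi$ with $\tau<1$, then*
$$\int_Ie^{pU\mu}\le C_\tau|I|,\qquad\iint_{D(I)}e^{2pU\mu}\le C_\tau|I|^2.$$

*Proof.* Jensen's inequality gives $e^{pU\mu}\le\mu(I)^{-1}\int(|I|/|\zeta-s|)^\tau d\mu(s)$, and likewise with $2p$ and $2\tau$. Integrate in $\zeta$. ∎

**Lemma 9.2.** *Let $\Delta\omega_n=2(\mathfrak p_n-\mathfrak n_n)$ in $D(I)$, with measures $\mathfrak p_n,\mathfrak n_n\ge0$ on $I$. Suppose that:*

- *$\mathfrak n_n$ is a density bounded in $L^q$, $q>1$, plus at most two atoms of mass at most $\pi/16$;*
- *$\iint e^{2\omega_n}\le C$, and $\omega_n(\zeta_0)\ge-C$ at a fixed nonreal point $\zeta_0\in D(I)$.*

*Then along a subsequence $\mathfrak p_n\rightharpoonup\mathfrak p$ and $\mathfrak n_n\rightharpoonup\mathfrak n$ locally, and $\omega_n\to\omega$ in $L^1_{loc}(D(I))$ and almost everywhere on $I$. Near each interior point $\alpha_0$ of $I$:*

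*(a) $e^\omega\le C|\zeta-\alpha_0|^{j/\pi}$, where $j=(\mathfrak p-\mathfrak n)(\{\alpha_0\})$;*

*(b) if $\mathfrak p(\{\alpha_0\})<\pi$, then for large $n$ the functions $e^{-\omega_n}$ are bounded in $L^2(d\alpha\,d\beta)$, and in $L^p(d\alpha)$ for some $p>1$.*

*Proof.* The functions $\omega_n-U\mathfrak n_n\le\omega_n$ are subharmonic, locally bounded above, and bounded below at $\zeta_0$. So they are precompact in $L^1_{loc}$, and $\mathfrak p_n$ is locally bounded.

On smaller discs write $\omega_n=U\mathfrak n_n-U\mathfrak p_n+h_n$, where the harmonic functions $h_n$ converge. Potentials of weakly convergent measures converge in $L^1(d\alpha)$, which gives the convergence on $I$.

For (a), the potential of an $L^q$ density is bounded, and $U\mathfrak p$ dominates the potential of its atom at $\alpha_0$. For (b), use $e^{-\omega_n}\le Ce^{U\mathfrak p_n}$ and Lemma 9.1 on a short interval. ∎

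**Lemma 9.3** (Lavrentiev; see [14] and [20, Chapters 5 and 7]). *Let $Z$ map $P_-$ conformally onto a domain whose boundary has chord-arc constant at most $N$, with $Z(\infty)=\infty$. There are $q>1$ and $C$, depending only on $N$, such that for all $\alpha\in\mathbb R$ and $y>0$,*
$$\Big(\frac1y\int_{\alpha-y}^{\alpha+y}|Z'|^q\Big)^{1/q}+\Big(\frac1{y^2}\iint_{\alpha+D_y^-}|Z'|^2\Big)^{1/2}\le C|Z'(\alpha-iy)|.$$

**Lemma 9.4.** *Let $b\ge0$, $y\le\ell/4$ and $|\zeta+iy|\le y/2$. Let $\mathrm{hm}_\zeta$ be harmonic measure at $\zeta$ in $D_\ell\setminus(-\infty,b]$. For $\rho\le\ell$ and $E\subset\mathbb R$,*
$$\mathrm{hm}_\zeta\{|z|\ge\rho\}\le C\sqrt{y/\rho},\qquad\mathrm{hm}_\zeta(E)\le C\sqrt{|E|/y}.$$

*Proof.* For the first bound, compare with $D_\rho\setminus(-\infty,0]$ and apply $z\mapsto\sqrt z$. For the second, compare with $\mathbb C\setminus(-\infty,b]$. The map $z\mapsto\sqrt{z-b}$ shows that harmonic measure there has density at most
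$$\frac{C\sqrt{|\zeta-b|}}{\sqrt{|s-b|}\,|\zeta-s|}\le\frac Cy+\frac C{\sqrt{y|s-b|}}.$$
Integrate over $E$ and use $\mathrm{hm}_\zeta\le1$. ∎

## References

1. S. Agrawal, *Angled crested like water waves with surface tension: Wellposedness of the problem*, arXiv:1909.09671.
2. S. Agrawal, *Angled crested like water waves with surface tension II: Zero surface tension limit*, arXiv:2009.13469.
3. S. Agrawal, *Rigidity of singularities of 2D gravity water waves*, J. Differential Equations 268 (2020).
4. S. Agrawal, N. Patel, *Self-similar solutions to the Hele-Shaw problem with surface tension*, arXiv:2507.19443.
5. T. Alazard, N. Burq, C. Zuily, *On the water-wave equations with surface tension*, Duke Math. J. 158 (2011).
6. K. Beyer, M. Günther, *On the Cauchy problem for a capillary drop. I*, Math. Methods Appl. Sci. 21 (1998).
7. J. Billingham, A. C. King, *Surface-tension-driven flow outside a slender wedge with an application to the inviscid coalescence of drops*, J. Fluid Mech. 533 (2005).
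8. H. Brezis, F. Merle, *Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions*, Comm. Partial Differential Equations 16 (1991).
9. A. Carballeira, G. Castro-López, E. García-Juárez, J. Gómez-Serrano, M. Pasquariello, *Self-similar solutions for capillary water waves*, arXiv:2611.31192.
10. F. Da Lio, L. Martinazzi, T. Rivière, *Blow-up analysis of a nonlocal Liouville-type equation*, arXiv:1503.08701.
11. A. I. Dyachenko, E. A. Kuznetsov, M. D. Spector, V. E. Zakharov, *Analytical description of the free surface dynamics of an ideal fluid*, Phys. Lett. A 221 (1996).
12. J. B. Garnett, *Bounded Analytic Functions*, Springer, 2007.
13. M. Ifrim, D. Tataru, *No solitary waves in 2D gravity and capillary waves in deep water*, Nonlinearity 33 (2020).
14. D. Jerison, C. Kenig, *Hardy spaces, $A_\infty$, and singular integrals on chord-arc domains*, Math. Scand. 50 (1982).
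15. H. Jia, V. Šverák, *Local-in-space estimates near initial time for weak solutions of the Navier–Stokes equations and forward self-similar solutions*, Invent. Math. 196 (2014).
16. J. B. Keller, M. J. Miksis, *Surface tension driven flows*, SIAM J. Appl. Math. 43 (1983).
17. R. H. Kinsey, S. Wu, *A priori estimates for two-dimensional water waves with angled crests*, Camb. J. Math. 6 (2018).
18. M. Korobkov, T.-P. Tsai, *Forward self-similar solutions of the Navier–Stokes equations in the half space*, Anal. PDE 9 (2016).
19. J. Leray, J. Schauder, *Topologie et équations fonctionnelles*, Ann. Sci. École Norm. Sup. 51 (1934).
20. Ch. Pommerenke, *Boundary Behaviour of Conformal Maps*, Springer, 1992.
21. S. Wu, *Well-posedness in Sobolev spaces of the full water wave problem in 2-D*, Invent. Math. 130 (1997).
22. S. Wu, *Wellposedness of the 2D full water wave equation in a regime that allows for non-$C^1$ interfaces*, Invent. Math. 217 (2019).
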